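# The limit laws of principal component analysis for an arbitrary covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all limit laws of the leading sample eigenvalues and their eigenvector overlaps as the sample size tends to infinity, with no assumption on the dimension or on the population spectrum. One explicit normalization works in every case. For Gaussian data the limit depends only on a decreasing sequence $b$ with $\sum b_i^3\le1$, and the possible limits form the closure of a family of finite deformed GOE laws. For independent non-Gaussian scores, only the fourth moments enter in addition. As consequences we obtain a necessary and sufficient condition on the covariance for joint Tracy–Widom fluctuations, and one for consistency of the leading eigenvector.

## 1. Introduction

We observe $n$ independent vectors
$$X_\mu=\sum_{i=1}^p\sqrt{\ell_i}\,z_{i\mu}\,\xi_i ,$$
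where $\ell_1\ge\dots\ge\ell_p>0$ and the $\xi_i$ are orthonormal. The real scores $z_{i\mu}$ are independent, with mean $0$, variance $1$ and $\mathbb Ez_{i\mu}^8\le C_0$. Their law may depend on $i$ but not on $\mu$, and $\kappa_i=\mathbb Ez_{i\mu}^4$. Everything except $C_0$ may depend on $n$. This is the model of Fan and Wang [FW], without their assumptions on $p$ and the $\ell_i$. It includes all centered Gaussian data.

Let $\hat\ell_j,\hat\xi_j$ be the ordered eigenvalues and unit eigenvectors of $n^{-1}\sum_\mu X_\mu X_\mu^T$. Put $\hat\ell_j=0$ for $j>p$, and give the eigenvectors independent random signs. Fan and Wang ask how the laws of these quantities depend on the interplay of $n$, $p$ and the population eigenvalues.

### 1.1 Previous results

Limit laws are known in several separate regimes.

* **Separated spikes.** Anderson [An] treated fixed $p$, and Paul [Pa] treated $p\asymp n$. Divergent spikes are treated in [FW, CHP]. Dinh, Le and Ho [DLH] treat a separated cluster of bounded size when the effective rank is $o(n)$.
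* **A regular edge.** The Tracy–Widom law for white data is due to Johnstone [Jo], and the joint version to Soshnikov [So]. For general covariances see [EK, LS, KY, DY] and, for dependent scores, Chen and Lyu [CL]. These results restrict $p/n$ and assume edge regularity, which is $\theta\ell_1\le1-c$ in the notation below.
* **Finitely many critical spikes.** See Baik, Ben Arous and Péché [BBP] for complex data and Bloemendal and Virág [BV] for real data. Eigenvectors of critical finite-rank deformations are studied in [BW, BWZ].

In the complex symmetry class, determinantal formulas give Airy processes with many parameters [BP, Di]. Such formulas are not available for real data. Tran and Vu [TV] obtain orders of magnitude for eigenvector errors under mild assumptions, and remark that limit theorems for arbitrary dimension, sample size and covariance seem very hard to obtain. We prove such a theorem.

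### 1.2 Results

Let $\theta\in(0,1/\ell_1)$ be the unique solution of
$$\sum_ia_i^2=n,\qquad a_i=\frac{\theta\ell_i}{1-\theta\ell_i}.$$
Put
$$E=n+\sum_ia_i,\qquad s=\Big(n+\sum_ia_i^3\Big)^{1/3},\qquad \rho=\frac{s^2}n,\qquad \pi_i=\frac{a_i(1+a_i)}E .$$
The $\pi_i$ sum to one. The normalized eigenvalues and overlaps are
$$\lambda_j=\frac{n\theta\hat\ell_j-E}{s},\qquad \omega_{ij}=\frac{\langle\hat\xi_j,\xi_i\rangle}{\sqrt{\pi_i}} .$$
The normalization of $\lambda_j$ is the one El Karoui [EK] introduced for regular edges. The parameters that determine the limit are
$$b_i=a_i/s,\qquad\gamma_i=(\kappa_i-3)\rho,$$
both set to zero for $i>p$. We have
$$\frac n{s^3}+\sum_ib_i^3=1,\quad \sum_ib_i^2=\frac1\rho,\quad b_i\le i^{-1/3},\quad s\ge n^{1/3},\quad\rho\le2 .\tag{1}$$
The set $\mathcal B=\{b_1\ge b_2\ge\dots\ge0:\sum b_i^3\le1\}$ is compact under coordinatewise convergence. So **every** sequence of models has a subsequence along which
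$$n\to\infty,\qquad b_i\to b_i^*,\qquad\gamma_i\to\gamma_i^*\quad\text{for each }i.\tag{2}$$
Put $c_*=1-\sum b_i^{*3}$. We say that $b^*$ has *finite type $N$* if $c_*=0$ and $b^*$ has exactly $N<\infty$ nonzero entries. Otherwise put $N=\infty$.

**Theorem 1.** Under (2), the array $(\lambda_j,\omega_{ij})_{i\ge1,\,j\le N}$ converges in finite-dimensional distributions to a real array $(\chi_j,\Omega_{ij})$ whose law $P_{b^*,\gamma^*}$ depends only on $(b^*,\gamma^*)$. Almost surely $\chi_1>\chi_2>\cdots$. If $N<\infty$, then $\lambda_{N+1}\to-\infty$ in probability. The law of $\chi_1$ has no atoms, except when $b_1^*=1$ and $\gamma_1^*=-2$.

If $p$ stays bounded, restrict to $i\le p$, or use the convention in Section 2.

**Theorem 2 (the limit laws).**

(a) If $b^*=0$, then $(\chi_j)$ is the Airy$_1$ point process. The $\Omega_{ij}$ are i.i.d. $N(0,1)$ and independent of it.

(b) Let $b^*$ have finite type $N$, and put $\tau=\sum b_i^{*2}$. Let $G$ be a symmetric $N\times N$ matrix with independent entries
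$$G_{ik}\sim N(0,\tau)\ \ (i<k),\qquad G_{ii}\sim N\Big(-\frac\tau{b_i^*}-\sum_kb_k^*,\ 2\tau+\tau^2\gamma_i^*\Big).$$
The $\chi_j$ are its eigenvalues. If $\phi_j$ are its unit eigenvectors, then $\Omega_{ij}=\sqrt\tau\,\phi_j(i)/b_i^*$ for $i\le N$. The other $\Omega_{ij}$ are i.i.d. $N(0,1)$, independent of $G$.

(c) Every $b^*\in\mathcal B$ occurs for Gaussian data, and $b^*\mapsto P_{b^*,0}$ is continuous for the convergence in Theorem 1. The set of all limit laws for Gaussian data is the closure of the laws in (b) with $\gamma^*=0$.

When $N<\infty$, the theorem can be applied again to the remaining components. For a fixed $k<p$, compute $\theta,E,s,\pi,b,\gamma$ from the *reduced model*, in which $\ell_1,\dots,\ell_k$ are deleted. Define $\lambda_j,\omega_{ij}$ from $\hat\ell_{k+j},\hat\xi_{k+j},\xi_{k+i}$ of the original data. Call $k$ a *break* if $k=0$ or $s(1-1/(\theta\ell_k))\to+\infty$.

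**Theorem 3.** If $k$ is a break and the reduced model satisfies (2), the conclusion of Theorem 1 holds. If moreover $N<\infty$ and $p>k+N$, then $k+N$ is a break.

Thus, along subsequences, every principal component of fixed index is covered.

**Corollary 4.** Let $n\to\infty$, without assuming (2).

(i) If $b_1\to0$, then $(\lambda_j)$ converges to the Airy$_1$ point process. For Gaussian data the converse holds: if some affine normalization of $(\hat\ell_j)_{j\ge1}$ converges to the Airy$_1$ point process, then $b_1\to0$.

(ii) $\langle\hat\xi_1,\xi_1\rangle^2\to1$ in probability if and only if $\pi_1\to1$.

(iii) Put $T_k=\sum_{j=2}^n(\hat\ell_1-\hat\ell_j)^{-k}$. If $b_1\to1$ and $\liminf\kappa_1>1$, then
$$\frac{T_1-n/\ell_1}{\sqrt{2T_2+(\kappa_1-3)n/\ell_1^2}}\Rightarrow N(0,1).$$

We also prove, for Gaussian data, every $n$, every covariance and $x\ge0$, that
$$\mathbb P(\lambda_1>x)\le C\exp\big(-c\min(x^{3/2},sx)\big)\tag{3}$$
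with absolute constants.

**Examples.**

1. In the divergent-spike regime of [FW], the bound $a_i\le\ell_i/(\ell_1-\ell_i)$ gives $\sum_{i\ge2}a_i^2=o(n)$. Hence $b_1\to1$ and $\rho\to1$. Theorem 2(b) gives their normal limit with variance $\kappa_1-1$, and $\pi_1$ gives their limiting squared overlap.
2. We have $a_1/a_k=1+(1+a_1)(\ell_1/\ell_k-1)$ and $a_1\le\sqrt n$. So the Tracy–Widom law holds, for any $p$, whenever the number of $\ell_i$ above $(1-C/\sqrt n)\ell_1$ tends to infinity, however slowly.
3. Let $\ell_i=1/(1+(i/p)^2)$. The limit is normal if $p^4/n\to0$ and Tracy–Widom if $p^4/n\to\infty$. If $p^4/n\to t\in(0,\infty)$, then $b_i^*\propto1/(i^2+\eta)$, where $\eta>-1$ solves $t\sum_i(i^2+\eta)^{-2}=1$. Here infinitely many population eigenvalues are critical at once, which lies outside all three regimes of Section 1.1.

**Scope.** We give no convergence rates, and no second-order fluctuations of $\omega_{11}^2$ when its limit is $1$. In their own regimes, some of the cited papers allow dependent scores or fewer moments.

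**Method.** For Gaussian data we expand in maps and reduce to maps of minimum degree three, as in [Ok, CMS, FS, Sod]. The main new estimate is (10), a bound on each reduced map that is uniform over all covariances. For other data we use Lindeberg replacement with a smooth cutoff, in the spirit of [TaV, PY]. Our cutoff is monotone in the matrix, which makes a non-Gaussian local law unnecessary.

Besides textbook facts, we use the following results.

* For an $n\times n$ standard Gaussian matrix $Z$, the top eigenvalues of $(Z^TZ-4n)/(2^{4/3}n^{1/3})$ converge jointly to the Airy$_1$ points $\mathsf A_1>\mathsf A_2>\cdots$ [Jo, So].
* $\log\mathbb P(\mathsf A_1>x)\sim-\frac23x^{3/2}$ [RRV].
* For a vector $z$ of our scores, $\|z^TPz-\operatorname{tr}P\|_{L^4}\le C\|P\|_F$ [BS, Lemma B.26].

## 2. Setup

We assume (2) from now on, and take $C_0\ge105$ so that Gaussian scores are allowed. Put $\sigma_i=\theta\ell_i=a_i/(1+a_i)$, and call $z_i=(z_{i\mu})_\mu\in\mathbb R^n$ the $i$-th *row*. For $i>p$ put $\sigma_i=0$ and let $z_i$ be independent standard Gaussian vectors. Define
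$$H^{(r)}=\frac1s\Big(\sum_{i>r}\sigma_iz_iz_i^T-E\Big).$$
The eigenvalues of $H^{(0)}$ are $\lambda_1,\dots,\lambda_n$. If $v_j$ are its unit eigenvectors, the singular value decomposition gives
$$\omega_{ij}=(1+s\lambda_j/E)^{-1/2}(1-\sigma_i)\,z_i\cdot v_j .\tag{4}$$
We take this as the definition for $i>p$. Note that $s/E\to0$.

For a symmetric $n\times n$ matrix $H$ put $m_H(x)=\operatorname{tr}(x-H)^{-1}-s$, and write $m_n^{(r)}=m_{H^{(r)}}$. These functions belong to the space $\mathcal E$ of functions
$$m(x)=\alpha-\beta x+\sum_j\Big(\frac1{x-\chi_j}+\frac{\chi_j}{1+\chi_j^2}\Big),$$
where $\alpha\in\mathbb R$, $\beta\ge0$, $\chi_1\ge\chi_2\ge\cdots$ lie in $[-\infty,\infty)$, and $\sum(1+\chi_j^2)^{-1}<\infty$. Terms with $\chi_j=-\infty$ are omitted. The finite $\chi_j$ are the *points* of $m$.

Convergence in $\mathcal E$ means locally uniform convergence on the upper half-plane $\mathbb C_+$ together with convergence of $\chi_1$. The continuity theorem for Herglotz functions and Montel's theorem give the following facts. The space $\mathcal E$ is Polish. Convergence in $\mathcal E$ implies convergence of each $\chi_j$, and locally uniform convergence off $(-\infty,\chi_1]$. The sets
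$$\{\chi_1<L,\ |m(L)|\le M,\ |m'(L)|\le K\}\tag{5}$$
are compact.

## 3. Gaussian data

In this section the rows are Gaussian, $r$ is fixed, and $\lambda_j$ denotes the eigenvalues of $H^{(r)}$. The constants $c,C$ are absolute.

### 3.1 The deterministic equation

For $0<y<s$ put $w=y/s$, $u=1-w$ and
$$A_i=\frac{\sigma_i}{1-\sigma_iu}=\frac{a_i}{1+a_iw},\qquad \psi_n(y)=\frac1s\Big(\frac nu+\sum_{i>r}A_i-E\Big).$$
Using $\sum a_i^2=n$, we get
$$\psi_n(y)=\frac n{s^3}\frac{y^2}u+\sum_{i>r}\frac{b_i^3y^2}{1+b_iy}+\sum_{i\le r}(b_i^2y-b_i)\ \le\ \frac n{s^3}\frac{y^2}u+\sum_{i\ge1}\frac{b_i^3y^2}{1+b_iy}.\tag{6}$$
So $\psi_n$ is convex, $\psi_n(0)\le0$ and $\psi_n(s-)=\infty$. By (1), $\psi_n(y)\le y^2/u$ and $\psi_n'(y)\ge y/(1+y)$. Its inverse $y_n(x)$ is therefore defined for $x>0$, and
$$y_n(x)\ge\min\big(s/2,\sqrt{x/2}\big),\qquad 0<y_n'(x)\le C(1+x^{-1/2}).\tag{7}$$
For Lipschitz $\varphi$, subtracting $\varphi(0)$ and using (1) and $b_i^4\le i^{-4/3}$ gives
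$$\frac n{s^3}\varphi(0)+\sum_{i>r}b_i^3\varphi(b_i)\to c_*\varphi(0)+\sum_{i>r}b_i^{*3}\varphi(b_i^*).\tag{8}$$
Hence $\psi_n$ converges to
$$\psi(y)=c_*y^2+\sum_{i>r}\frac{b_i^{*3}y^2}{1+b_i^*y}+\sum_{i\le r}(b_i^{*2}y-b_i^*).$$
By convexity, $y_n\to y_*$ and $y_n'\to y_*'$, where $y_*=\psi^{-1}$.

**Proposition 5.** For Gaussian rows, $m_n^{(r)}$ converges in law in $\mathcal E$ to a limit depending only on $(b^*,r)$. For each $\varepsilon>0$ there is $K$ such that, for all $n$ and all $L\ge K$, with probability at least $1-\varepsilon$,
$$\lambda_1\le L-1,\qquad|m_n^{(r)}(L)+y_n(L)|\le K,\qquad|(m_n^{(r)})'(L)|\le K .$$

### 3.2 Expansion in maps

Let $W=\sum_{i>r}\sigma_iz_iz_i^T$. Take $q$ polygons with $2k_1,\dots,2k_q$ sides and corners colored alternately white and black. Glue the sides in pairs so that colors match. The result is a bipartite map, not necessarily orientable, with $q$ labelled faces. Its *weight* has a factor $n$ for each white vertex and a factor $\sum_{i>r}\sigma_i^d$ for each black vertex of degree $d$. By Wick's formula, the joint cumulant of $\operatorname{tr}W^{k_1},\dots,\operatorname{tr}W^{k_q}$ is the total weight of the connected gluings.

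Put $Z(t)=\sum_je^{t\lambda_j}=e^{-tE/s}\operatorname{tr}e^{tW/s}$. On $\sum t_j<s/2$ the exponential series converge absolutely under the expectation. There the measure
$$\Gamma_q(dt)=\operatorname{cum}\big(Z(t_1),\dots,Z(t_q)\big)\prod_j\frac{dt_j}{t_j}$$
is a sum over connected gluings of *positive* measures, each defined on all of $(0,\infty)^q$. Write $\Gamma_q=\sum_{\nu\ge-1}\Gamma_{q,\nu}$ according to the *excess* $\nu=\#\text{edges}-\#\text{vertices}$.

Take Laplace transforms at $x_1,\dots,x_q>0$, and put $\zeta_j=E+sx_j$. A gluing contributes its weight times $\prod_j(k_j\zeta_j^{k_j})^{-1}$. An isomorphism class of colored maps with labelled faces arises from $\prod_j(2k_j)/|\mathrm{Aut}|$ gluings. So it contributes
$$\frac{2^q}{|\mathrm{Aut}|}\cdot\text{weight}\cdot\prod_j\zeta_j^{-k_j}.$$
We assign one factor $1/\zeta_j$ to each white corner of face $j$, and one factor $\sigma_i$ to each corner at a black vertex carrying index $i$.

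**Trees ($\nu=-1$).** Let $u$ be the sum of $\text{weight}\cdot\zeta^{-k-1}$ over plane trees with a white root and $k\ge0$ edges. Decomposing at the root gives
$$u=\frac{n}{\zeta-\sum_{i>r}\sigma_i/(1-\sigma_iu)} .$$
Iterating from $0$ counts trees of bounded height, so the series converges to the smallest positive solution. This is $u=1-y_n(x)/s$. The tree part $Z_0(t)$ of $\mathbb EZ(t)$ therefore satisfies
$$\int_0^\infty e^{-tx}Z_0(t)\,dt=s-y_n(x),\qquad\int_0^\infty te^{-tx}Z_0(t)\,dt=y_n'(x).\tag{9}$$

**Removing trees.** In a map with $\nu\ge0$, delete leaves repeatedly to obtain its *core*. Write $u_j,A_{ij}$ for $u,A_i$ at $y=y_n(x_j)$. Summing over all trees attached in a corner of face $j$ changes its factor from $1/\zeta_j$ to $u_j/n$ if the corner is white, and from $\sigma_i$ to $A_{ij}$ if it is black.

Each face has equally many corners of each color, so we may move a factor $\sqrt{u_j/n}$ from each white corner to a black one. A core vertex with corners in faces $j_1,\dots,j_d$ then has weight
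$$V^\circ_d=n\prod_{k=1}^d\sqrt{u_{j_k}/n}\qquad\text{or}\qquad V^\bullet_d=\sum_{i>r}\prod_{k=1}^dA_{ij_k}\sqrt{u_{j_k}/n},$$
according to its color. Both are at most $1$ when $d=2$. For degree-two vertices between faces $j$ and $k$, subtracting the two equations $\zeta=n/u+\sum_{i>r} A_i$ gives
$$\Delta(x_j,x_k):=1-V_2^\circ V_2^\bullet=\rho\,u_ju_k\,\frac{x_j-x_k}{y_n(x_j)-y_n(x_k)},$$
read as a derivative on the diagonal. In particular $\Delta/\rho$ has a positive limit.

**One cycle ($\nu=0$).** The core is a cycle of length $2k$. Its neighborhood is a Möbius band ($q=1$, $|\mathrm{Aut}|=4k$) or an annulus ($q=2$, $|\mathrm{Aut}|=2k$). So the transforms of $\Gamma_{1,0}$ and $\Gamma_{2,0}$ are $-\frac12\log\Delta(x,x)$ and $-2\log\Delta(x_1,x_2)$.

**Higher excess ($\nu\ge1$).** Suppress the degree-two vertices of the core. The result is a *scheme*, a map of minimum degree at least three, with arbitrarily colored vertices. Summing over the path that replaces a scheme edge gives $1/\Delta$ if its ends have different colors, $V_2^\circ/\Delta$ if both are black, and $V_2^\bullet/\Delta$ if both are white. By the orbit–stabilizer formula, the transform of $\Gamma_{q,\nu}$ is the sum, over uncolored schemes with labelled faces, of $2^q/|\mathrm{Aut}|$ times the sum over colorings of the product of these edge and vertex weights.

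A scheme has at most $2\nu$ vertices, $3\nu$ edges and $\nu+2$ faces. Cutting the $\nu+1$ edges outside a spanning tree encodes it by a plane tree with $O(\nu)$ edges, a pairing of $2\nu+2$ leaves, and $\nu+1$ twists. So there are at most $(C\nu)^\nu$ unlabelled schemes.

### 3.3 Uniform bounds

We claim that, for $x_1=\dots=x_q=x$, every colored scheme satisfies
$$\prod(\text{edge weights})\prod(\text{vertex weights})\le\Big(\frac2{x\,y_n(x)}\Big)^\nu.\tag{10}$$
Put $S=\sum_{i\ge1}a_i^3/(1+a_iw)$. Since $\Delta=1-u^2n^{-1}\sum_{i>r}A_i^2$, we have
$$\Delta\ge1-u^2\ge w,\qquad\Delta\ge\frac1n\sum_{i\ge1}(a_i^2-A_i^2)\ge\frac{wS}n.$$
Also $A_i\le1/w$, so $\sum_iA_i^d\le w^{3-d}S\le w^{2-d}n\Delta$ for $d\ge3$. Hence, for $d\ge3$,
$$V_d^\circ,\ V_d^\bullet\ \le\ \Delta\Big(\frac u{nw^2}\Big)^{(d-2)/2}.$$
Each edge weight is at most $1/\Delta$, and the sum of $(d-2)/2$ over vertices is $\nu$. So the product in (10) is at most $(u/(nw^2\Delta))^\nu$. Finally, (6) gives
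$$x\,y_n(x)\le nw^3/u+w^3S\le2nw^2\Delta/u .$$
This proves (10).

Sum (10) over schemes, labellings and colorings. Then apply the exponential Markov inequality with $x=\nu/(qT)$, and use (7). This gives
$$\Gamma_{q,\nu}\big((0,T]^q\big)\le q!\,\Big(\frac{C(qT)^{3/2}}{\sqrt\nu}+\frac{CqT}s\Big)^\nu\qquad(\nu\ge1).\tag{11}$$

For $\nu=0$, note that $1-\Delta$ is a power series in $1/\zeta_1,1/\zeta_2$ with nonnegative coefficients. It is therefore the Laplace transform of a positive measure, whose mass is at most one because $\Delta>0$. The inequality $(v+v^2/2)e^{-v}\le1-e^{-v}$ then gives $x|\partial_j\Delta|\le\Delta$ and $x^2|\partial_1\partial_2\Delta|\le2\Delta$ at $(x,x)$. Differentiating the transforms at $x=1/T$ yields
$$\int_{(0,T]^q}t_1\cdots t_q\,d\Gamma_{q,0}\le CT^q\qquad(q=1,2).\tag{12}$$

Put $I_T=\int_T^{2T}Z(t)\,dt/t$. By (7), (9), (11) and (12),
$$\mathbb EI_T\le C(T^{-2}+e^{CT^3})\qquad(0<T\le cs).\tag{13}$$
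If $\lambda_1>x\ge1$, then $I_T\ge e^{Tx}\log2$. Taking $T=c\min(\sqrt x,s)$ proves (3). Since $Z$ is convex, (13) also shows that $Z(t)$ is tight for each $t>0$.

For $T=c/q$, the same bounds show that $I_T$ has mean at most $Cq^2$ and $k$-th cumulant in $[0,Ck!]$ for $2\le k\le q$. Evaluating the truncated cumulant generating series at $1/(2q)$ gives
$$\mathbb EI_{c/q}^{\,q}\le q!\,(2q)^qe^{Cq}\le(Cq)^{2q}.\tag{14}$$

### 3.4 Proof of Proposition 5

**The cumulants converge.** Fix a scheme and $x_1,\dots,x_q>0$. Multiply each edge weight by $\rho$ and each vertex weight by $\rho^{-d/2}$, which leaves the product unchanged. Up to factors $1+o(1)$, the white and black vertex weights become
$$\frac n{s^d}\qquad\text{and}\qquad\sum_{i>r}\prod_{k=1}^d\frac{b_i}{1+b_iy_n(x_{j_k})}.$$
Both are at most $1$. We have $V_2^\circ\to1$ and $V_2^\bullet=1+O(\rho)+o(1)$. The latter factor occurs only next to a white scheme vertex, and $\rho\, n/s^3=1/s\to0$. So both factors may be replaced by $1$.

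The sum over colorings now factorizes. By (8) it converges to
$$\prod_{\text{edges}}\frac{y_*(x_j)-y_*(x_k)}{x_j-x_k}\ \prod_{\text{vertices}}\Big(c_*\mathbf 1_{d=3}+\sum_{i>r}\prod_{k=1}^d\frac{b_i^*}{1+b_i^*y_*(x_{j_k})}\Big),$$
where $j,k$ are the faces on the two sides of an edge. By the continuity theorem for Laplace transforms, $\Gamma_{q,\nu}$ converges vaguely on $(0,\infty)^q$ for $\nu\ge1$.

The same holds for $\nu=-1$, by the second formula in (9). For $\nu=0$, apply the continuity theorem to $(1-e^{-\sum t_j})\Gamma_{q,0}$, whose transform involves only ratios of values of $\Delta$. By (11) we may sum over $\nu$. Thus all joint moments of the variables $\int fZ\,dt$, with $f\in C_c(0,\infty)$, converge to limits depending only on $(b^*,r)$.

**The points converge.** By (13), the sequence $(\lambda_j)$, padded with $-\infty$, is tight in $[-\infty,\infty)^{\mathbb N}$. Let $(\chi_j)$ be a subsequential limit. Since $\sum_{j>J}e^{t\lambda_j}\le Z(t/2)^2/J$, the function $Z(t)$ converges jointly and locally uniformly to $\sum_je^{t\chi_j}$.

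The Laplace transforms $\mathbb E\prod_k\sum_je^{t_k\chi_j}$ of the moment measures are therefore determined by $(b^*,r)$. So are the joint moments of the numbers of points $\mathcal N_1,\dots,\mathcal N_k$ in any bounded intervals. By (14), each $\sqrt{\mathcal N_i}$ has an exponential moment. Attach independent random signs to the $\sqrt{\mathcal N_i}$. The resulting vector has known moments and an exponential moment, so its law is determined. Hence the law of $(\chi_j)$ is determined.

**The function $m$ converges.** For $x>\max(\lambda_1,0)$ and $0<\eta\le c$, formula (9) gives
$$m_n^{(r)}(x)+y_n(x)=\sum_j\frac{e^{-\eta(x-\lambda_j)}}{x-\lambda_j}-\int_\eta^\infty e^{-tx}Z_0\,dt+\int_0^\eta e^{-tx}(Z-Z_0)\,dt.\tag{15}$$
By (11) and (12) with $q=1,2$, the last integral has $L^2$ norm at most $C\eta$.

First take $\eta=c$ and $x=L\ge\max(1,\lambda_1+1)$. The first two terms on the right are bounded by $Z(c)$ and $y_n'(1)/c$. This gives the asserted bound on $m_n^{(r)}(L)+y_n(L)$. The derivative bound follows from (7) and $|m'(L)|\le2(m(L)-m(L+1))$. By (5), $m_n^{(r)}$ is tight in $\mathcal E$.

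For all but countably many $\eta$, the middle term of (15) converges, by (9). Let $n\to\infty$ and then $\eta\to0$. In any subsequential limit, $m(x)$ on the event $\{\chi_1<x\}$ is then a limit in probability of functions of the points that depend only on $(b^*,r)$. So the limit law is unique. ∎

## 4. Changing the laws of the rows

Let $e_1,\dots,e_n$ be the standard basis and $e_0=n^{-1/2}(1,\dots,1)$. For $H<L$ put
$$R=(L-H)^{-1},\qquad d_\mu=\frac ns\,e_\mu^TRe_\mu,\qquad D=\frac1n\sum_{\mu=0}^nd_\mu^4 .$$

**Lemma 6.** Let $L=L_0\le L_1,\dots,L_k$ and $K,Y\ge1$. Let $F$ have bounded derivatives of orders $0$ to $4$, and vanish unless its first two arguments are at most $K$ and its third is at most $-Y$. Put
$$\Phi(H)=F\big(D,\operatorname{tr}R^2,m_H(L_0),\dots,m_H(L_k)\big)$$
if $H<L$, and $\Phi(H)=0$ otherwise. Changing the laws of the rows $i\in J$, within our assumptions, changes $\mathbb E\Phi(H^{(r)})$ by at most
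$$C\Big(n^{-1/12}+\min\big(1/Y,\ \max_{i\in J}b_i\big)\Big).$$
The constant depends only on $C_0$, $K$, $k$ and the derivative bounds.

*Proof.* Change one row $z=z_i$ at a time, and condition on $H=H^{(r)}-\sigma_izz^T/s$. The top eigenvalue, $D$, $\operatorname{tr}R^2$ and $m(L)$ are all increasing functions of the matrix. So $\Phi(H^{(r)})$ vanishes for every $z$ unless $H$ itself satisfies
$$H<L,\qquad D\le K,\qquad\operatorname{tr}R^2\le K,\qquad m_H(L)\le-Y.$$
Assume this. From now on $R,d_\mu,D$ refer to $H$. The bound on $D$ gives
$$\max_{0\le\mu\le n}e_\mu^TRe_\mu\le(Kn)^{1/4}\frac sn\le C\delta,\qquad\sum_{\mu=1}^nR_{\mu\mu}^2\le C\rho,\qquad\text{where }\delta=\rho n^{-1/12}.\tag{16}$$
Put $R_l=(L_l-H)^{-1}$, $U_l=z^TR_lz-\operatorname{tr}R_l$, and
$$h_l=\frac{b_i}{1-b_im_H(L_l)}\le h:=\min(b_i,1/Y),\qquad t_l=\frac{h_l}{1-h_lU_l}.$$
If $h_0U_0<1$, then $H^{(r)}<L$, and by the Sherman–Morrison formula its resolvent at $L_l$ is $R_l+t_lR_lzz^TR_l$. With $P_\mu=Re_\mu e_\mu^TR/(e_\mu^TRe_\mu)$, the arguments of $F$ are then
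$$\frac1n\sum_\mu d_\mu^4(1+t_0z^TP_\mu z)^4,\qquad\operatorname{tr}R^2+2t_0z^TR^3z+t_0^2(z^TR^2z)^2,\qquad m_H(L_l)+t_lz^TR_l^2z .$$

Each matrix $P$ among $R_l,R_l^2,R^3,P_\mu$ satisfies $0\le P\le CR$. Hence
$$\|P\|_F\le C,\qquad|P_{\mu\nu}|\le C\delta,\qquad\sum_\mu P_{\mu\mu}^2\le C\rho.\tag{17}$$
The matrices $R_l^2,R^3,P_\mu$ also have trace at most $C$. Call these *light*. The variable
$$\Lambda=1+\sum_l\big(|U_l|+z^TR_l^2z\big)+z^TR^3z+\Big(\frac1n\sum_\mu d_\mu^4(z^TP_\mu z)^4\Big)^{1/4}$$
then satisfies $\mathbb E\Lambda^4\le C$.

Let $g(v)$ be $F$ evaluated at the arguments above with every $h_l$ replaced by $vh_l$. By Hölder's inequality, $|g^{(j)}(v)|\le C(h\Lambda)^j$ for $j\le4$ whenever $0\le vh\Lambda\le1/2$. Therefore
$$\Big|\Phi(H^{(r)})-\sum_{j=0}^3\frac{g^{(j)}(0)}{j!}\Big|\le C(h\Lambda)^4 .$$
For $h\Lambda\le1/2$ this is Taylor's theorem. Otherwise every term on the left is $O((h\Lambda)^4)$.

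For $1\le j\le3$, $g^{(j)}(0)$ is a linear combination of products of $j$ factors, with coefficients independent of $z$ and of total absolute value $O(h^j)$. Each factor is some $U_l$ or a light form $z^TPz$. *Every product contains a light form*, because each $t_l$ above is multiplied by one.

The means of the factors are bounded and do not depend on the law of $z$. Their covariances are
$$2\operatorname{tr}PP'+(\kappa_i-3)\sum_\mu P_{\mu\mu}P'_{\mu\mu}.$$
The second term is $O(\rho)$ in general, and $O(\delta)$ if one matrix is light. The part of a third joint cumulant that depends on the law is a bounded linear combination of the following sums and their permutations:
$$\sum_\mu P_{\mu\mu}P'_{\mu\mu}P''_{\mu\mu},\quad\sum_\mu P_{\mu\mu}(P'P'')_{\mu\mu},\quad\sum_{\mu,\nu}P_{\mu\nu}P'_{\mu\nu}P''_{\mu\nu},\quad\sum_{\mu,\nu}P_{\mu\mu}P'_{\mu\nu}P''_{\nu\nu}.$$
By (17), the first three are $O(\delta)$ and the last is $O(\rho)$.

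So changing this row costs $O(\delta h^2+\rho h^3+h^4)$. Sum over $i\in J$, using $\sum b_i^2=1/\rho$ and $\sum b_i^3\le1$. ∎

**Lemma 7.** Fix $r$, $\varepsilon\in(0,1)$ and $Y\ge1$. There are $K,L,M$ such that, for large $n$ and any laws of the rows, $H^{(r)}$ satisfies
$$H^{(r)}<L,\qquad\operatorname{tr}R^2\le K,\qquad D\le1+\varepsilon,\qquad-M\le m_n^{(r)}(L)\le-Y\tag{18}$$
with probability at least $1-\varepsilon$. Consequently $m_n^{(r)}$ is tight in $\mathcal E$, and every limit point has $m(+\infty)=-\infty$ almost surely. Moreover, with $\mathcal R=(\mathrm i-H^{(r)})^{-1}$,
$$\max_{0\le\mu\le n}|\mathcal Re_\mu|\to0,\qquad\sum_{\mu=1}^n|\mathcal R_{\mu\mu}-s/n|^2\to0\qquad\text{in probability.}\tag{19}$$

*Proof.* For Gaussian rows, conditionally on the spectrum, rotation invariance gives
$$\|d_\mu-1\|_{L^4}\le\big(|m_n^{(r)}(L)|+C\|R\|_F\big)/s.$$
Take $K_0\ge2$ from Proposition 5 with $\varepsilon/3$, and put $K=K_0+1$. Choose $L\ge K_0$ with $y_*(L)>Y+K+1$, and put $M=y_*(L)+K+1$. For large $n$, with probability at least $1-\varepsilon/2$, the Gaussian model satisfies the last three conditions of (18) with margins $1$, $\varepsilon/2$ and $1$.

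Apply Lemma 6 to a product of smooth cutoffs with these margins. Its derivatives are bounded in terms of $\varepsilon$ alone, so the error is at most $C_\varepsilon(n^{-1/12}+1/Y)$. We may enlarge $Y$ at the outset, so (18) follows. Tightness follows from (5). The limit at $+\infty$ follows because $Y$ is arbitrary and $m$ is decreasing to the right of its points.

On the event (18), we have $\mathcal R^*\mathcal R\le CR$ and $|\mathcal R-R|\le CR^2\le C'R$, with constants depending on $K,L$. So (16) gives the first part of (19). It also shows that the diagonal of $\mathcal R-R$ has squared norm $O(\delta\operatorname{tr}R^2)=o(1)$. Finally, since $n^{-1}\sum_{\mu\ge1}d_\mu=1+m_n^{(r)}(L)/s$,
$$\sum_{\mu\ge1}(R_{\mu\mu}-s/n)^2=\frac\rho n\sum_{\mu\ge1}(d_\mu-1)^2\le\rho\big(\sqrt D-1+2M/s\big)\le2\varepsilon+o(1).$$
As $\varepsilon$ is arbitrary, the second part follows. ∎

## 5. Adding finitely many rows

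Let $H=H^{(r)}$. Take a fixed number $k$ of rows independent of $H$, relabelled $z_1,\dots,z_k$, and define the $k\times k$ matrix function
$$Q_n(x)=\big(z_i^T(x-H)^{-1}z_l-s\delta_{il}\big)_{i,l\le k}.$$

**Lemma 8.** Suppose $m_H\Rightarrow m$ in $\mathcal E$, where $m$ has points $\chi_j$ and coefficient $\beta$. Then $(m_H,Q_n)\Rightarrow(m,Q)$, locally uniformly on $\mathbb C_+$, where
$$Q(x)=m(x)I+\sum_j\frac{g_jg_j^T-I}{x-\chi_j}+\Xi .\tag{20}$$
Given $m$, the $g_j$ are independent $N(0,I_k)$ vectors, and $\Xi$ is an independent symmetric matrix with independent centered Gaussian entries. These have variance $\beta$ off the diagonal and $2\beta+\gamma_i^*$ on it.

*Proof.* By Skorokhod representation and conditioning, we may assume that $H$ is deterministic, $m_H\to m$, and (19) holds. Write $\lambda_j,v_j$ for the eigenpairs of $H$. Let $N'$ be the number of points of $m$, and fix a real $L>\chi_1$.

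By (19), $\max_{0\le\mu\le n}|v_j\cdot e_\mu|\to0$ for each fixed $j\le N'$. Choose $J_n\to N'$ so slowly that this maximum and $|\lambda_j-\chi_j|$ are $o(1/J_n)$, uniformly in $j\le J_n$. Put $P=\sum_{j>J_n}v_jv_j^T/(L-\lambda_j)$. Then $\|P\|\to0$, and $\operatorname{tr}P^2\to\beta$ because $m_H'(L)\to m'(L)$. Replacing $L$ by a fixed $x\in\mathbb C_+$ changes $P$ by $o(1)$ in Frobenius norm. So (19) gives
$$\sum_\mu(P_{\mu\mu}-s/n)^2\to0.\tag{21}$$

In the spectral expansion of $Q_n-m_HI$, the terms $J<j\le J_n$ have total $L^2$ norm at most $C(\sum_{j>J}|x-\chi_j|^{-2})^{1/2}+o(1)$. It therefore suffices to find the joint limit of finitely many $z_i\cdot v_j$ together with the variables $z_i^TPz_l-\delta_{il}\operatorname{tr}P$.

Their covariances have the required limits. Indeed, by (21),
$$\operatorname{Var}(z_i^TPz_i)=2\operatorname{tr}P^2+(\kappa_i-3)\sum_\mu P_{\mu\mu}^2\to2\beta+\gamma_i^*,$$
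$$\operatorname{Cov}(z_i^TPz_i,\ z_i\cdot v_j)=\mathbb Ez_{i1}^3\,\sqrt\rho\,(v_j\cdot e_0)+o(1)\to0 .$$
The others are the same as for Gaussian rows.

Any linear combination of these variables has the form $f\cdot z+z^TAz-\operatorname{tr}A$. Here $z\in\mathbb R^{kn}$ is the concatenation of the rows, $|f|+\|A\|_F=O(1)$, and $\|f\|_\infty+\|A\|\to0$. This expression is multilinear in the independent pairs $(z_\alpha,z_\alpha^2-1)$. As in the invariance principle [MOO], replace the pairs one at a time by Gaussian pairs with the same covariance. By Taylor's theorem, the expectation of a smooth test function changes in total by at most
$$C\sum_\alpha\big(f_\alpha^2+(A^2)_{\alpha\alpha}\big)^{3/2}\to0.$$
The result is a Gaussian polynomial of degree two with the same variance, whose quadratic part has operator norm $o(1)$. Diagonalizing that part shows that it is asymptotically normal.

This proves convergence at finitely many $x$. Since $-Q_n$ is a matrix Herglotz function, tightness at one point implies tightness for locally uniform convergence. ∎

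Now let $H^+=H+s^{-1}\sum_{i\le k}\sigma_iz_iz_i^T$, with eigenpairs $\lambda_j^+,v_j^+$. We allow any $\sigma_i\ne1$. Put $\Sigma=\operatorname{diag}(\sigma_i)$, $B=s^{-1}\Sigma(I-\Sigma)^{-1}$ and $w_j=((1-\sigma_i)z_i\cdot v_j^+)_{i\le k}$. For rows of our model, $B=\operatorname{diag}(b_i)$. We have
$$I-(s+Q_n)\Sigma/s=(I-Q_nB)(I-\Sigma).$$
So the determinant and inverse formulas for finite-rank perturbations give
$$m_{H^+}=m_H+\partial_x\log\det(I-Q_nB),\qquad\sum_j\frac{w_jw_j^T}{x-\lambda_j^+}-s(I-\Sigma)=(I-Q_nB)^{-1}Q_n.\tag{22}$$

These identities pass to the limit whenever $B$ converges. Indeed, $m(+\infty)=-\infty$ forces $\beta>0$ or infinitely many points. Hence
$$-\operatorname{Im}Q(x)=\operatorname{Im}x\,\Big(\beta I+\sum_j\frac{g_jg_j^T}{|x-\chi_j|^2}\Big)$$
is almost surely positive definite on $\mathbb C_+$. If $B$ is real symmetric and $v=BQv$, then $v^*Qv=(Qv)^*B(Qv)$ is real, so $v=0$. Thus $\det(I-QB)$ has no zeros on $\mathbb C_+$.

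## 6. Proofs of the theorems

### 6.1 Convergence of $m_n^{(r)}$

Fix $r$. For $k\ge r$, let $m_n^{r,k}$ be $m_n^{(r)}$ with all rows $i>k$ replaced by Gaussian rows. By Proposition 5, Lemma 8, (22) and Lemma 7, it converges in law in $\mathcal E$ to a limit depending only on $(b^*,\gamma^*,r,k)$.

Let $\Psi$ be continuous on $\mathcal E$ with $|\Psi|\le1$, and let $\varepsilon>0$. Apply Lemma 7 with $Y=2$. Its constants do not depend on $k$. On the compact set (5), evaluations at real points $L_l\ge L$ are continuous and separate points. By Stone–Weierstrass, $\Psi$ is within $\varepsilon$ there of a smooth, compactly supported function of finitely many evaluations, bounded by $2$.

Multiply this function by a cutoff that equals $1$ on (18) and satisfies the support condition of Lemma 6 with $Y=1$. We obtain
$$\limsup_n\big|\mathbb E\Psi(m_n^{(r)})-\mathbb E\Psi(m_n^{r,k})\big|\le C\varepsilon+C_{\Psi,\varepsilon}\,b_{k+1}^*.\tag{23}$$
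Let $k\to\infty$ and then $\varepsilon\to0$. Together with tightness, this shows that $m_n^{(r)}$ converges to a law $\Pi_r$ depending only on $(b^*,\gamma^*,r)$.

### 6.2 Two explicit cases

Suppose $b^*$ has exactly $r<\infty$ nonzero entries, and put $\tau=\sum b_i^{*2}$. By (23) with $k=r$, $\Pi_r$ is the limit for Gaussian rows. We may compute it in any convenient Gaussian model. Every decreasing positive sequence with $\sum a_i^2=n$ arises, from $\ell_i=a_i/(1+a_i)$.

*If $c_*=0$,* take $p=r$ and $a_i=b_i^*\sqrt{n/\tau}$. Then $H^{(r)}=-E/s$, and
$$m_n^{(r)}(x)=\frac{sn}{E+sx}-s\ \to\ -\frac{x+\sum b_i^*}\tau .\tag{24}$$
So $\Pi_r$ has no points, and $\beta=1/\tau$.

*If $c_*>0$,* put $\bar s=(2n/c_*)^{1/3}$. Take $a_i=\bar sb_i^*$ for $i\le r$, followed by $n$ entries equal to $\bar a=(1-\tau\bar s^2/n)^{1/2}$. Then $s\sim\bar s$, and $H^{(r)}$ is an affine image of a square white Wishart matrix. Also
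$$\frac1s\Big(\frac{4n\bar a}{1+\bar a}-E\Big)=-\frac{n(1-\bar a)^2}{s(1+\bar a)}-\sum_{i\le r}b_i\ \to\ -\frac{\tau^2}{4c_*}-\sum b_i^* .$$
So the points of $\Pi_r$ are a deterministic shift of $(c_*^{1/3}\mathsf A_j)$. For $b^*=0$ they are exactly $(\mathsf A_j)$.

### 6.3 The number of points, and simplicity

Suppose $b_i^*>0$. Lemma 8 with the single row $z_i$ couples $m\sim\Pi_i$ with
$$m+\partial_x\log(1-b_i^*Q)\sim\Pi_{i-1}.$$
The scalar function $Q$ has a simple pole at each distinct point of $m$. It is strictly decreasing between poles, and $Q(+\infty)=-\infty$. If $m$ has finitely many points, then $\beta>0$ and $Q(-\infty)=+\infty$.

Passing from $\Pi_i$ to $\Pi_{i-1}$ lowers each multiplicity by one and adds the zeros of $1-b_i^*Q$ as simple points. This has two consequences.

* A finite number of points increases by exactly one, and an infinite number stays infinite.
* A point of multiplicity $k\ge2$ under $\Pi_{i-1}$ had multiplicity $k+1$ under $\Pi_i$.

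If $b^*$ has finitely many nonzero entries, Section 6.2 now shows that $\Pi_0$ has exactly $N$ points, all simple.

If all $b_i^*>0$, the first consequence gives infinitely many points. By the second, the $\Pi_0$-probability of a multiple point in $[-K,\infty)$ is at most the $\Pi_r$-probability of at least $r+2$ points there. Since $H^{(r)}\le H^{(0)}$, this is at most $\Pi_0(\chi_{r+2}\ge-K)$, which tends to $0$ as $r\to\infty$. So the points are simple.

When $b_1^*>0$, the same arguments show that $\Pi_1$ has simple points. Hence
$$\text{the points of }\Pi_0\text{ are exactly the zeros of }1-b_1^*Q.\tag{25}$$
Given $m\sim\Pi_1$ and a real $x$ that is not a point of $m$, the variable $Q(x)$ has a continuous law unless $m$ has no points and $\Xi=0$. By (24), this exception means $b_1^*=1$ and $\gamma_1^*=-2$. This proves the assertion on atoms for $b_1^*>0$. For $b^*=0$, $\chi_1$ has the Tracy–Widom law, which is continuous.

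### 6.4 Eigenvectors, and the proofs of Theorems 1 and 2

Apply Lemma 8 and (22) to $H^{(k)}$ and the first $k$ rows, and put $B^*=\operatorname{diag}(b_i^*)_{i\le k}$. The matrix measures $\sum_jw_jw_j^T\delta_{\lambda_j}$ converge vaguely in law, jointly with the eigenvalues, to the representing measure of $(I-QB^*)^{-1}Q$. The limiting points are simple, so $w_jw_j^T$ converges to the residue at $\chi_j$. The signs are independent and uniform, so $w_j$ converges too. By (4), this completes the proof of Theorem 1.

If $b^*=0$, the residues are $g_jg_j^T$. This proves Theorem 2(a).

For (b), take $k\ge N$, and let $+$ denote the first $N$ indices. By (22), the rows with $b_i^*=0$ do not change the limit of $m$. So $Q=mI+\Xi$, with $m$ given by (24). Put $G=\tau\Xi_{++}-\tau(B_+^*)^{-1}-\sum b_i^*$. Then $(B_+^*)^{-1}-Q_{++}=(x-G)/\tau$, and
$$(I-QB^*)^{-1}Q=Q+\tau\,Q_{\cdot+}(x-G)^{-1}Q_{+\cdot}.$$
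Thus $(\Omega_{ij})_{i\le k}=\sqrt\tau\,Q_{\cdot+}(\chi_j)\phi_j$. Its first $N$ entries are $\sqrt\tau\,\phi_j(i)/b_i^*$. The others are $\sqrt\tau\,\Xi_{i+}\phi_j$, which are independent standard normals given $G$. This proves (b).

For (c), finite types occur by Section 6.2. They are dense in $\mathcal B$: truncate, then append many tiny entries to make the cubes sum to one. A diagonal argument shows that every $b^*$ occurs.

If $b^{[k]}\to b^*$, choose for each $k$ a Gaussian model with $n\ge k$ whose parameters and law are within $1/k$ of $b^{[k]}$ and $P_{b^{[k]},0}$. Theorem 1, applied to these models, gives continuity. ∎

### 6.5 Proof of Theorem 3

Use the normalization of the reduced model. At a break, the $k$ deleted rows have $\sigma_i>1$, and their entries in $B$ are negative and tend to $0$. Passing to a subsequence, assume their $\gamma_i$ converge.

Apply Lemma 8 and (22) to these rows together with any fixed number of leading rows of the reduced model. In the limit, $I-QB$ is block triangular, with an identity block for the deleted rows. So the limit of $m$ on $\mathbb C_+$, and of the block of $(I-Q_nB)^{-1}Q_n$ belonging to the reduced model, are the same as without the deleted rows.

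It remains to identify the indices. By interlacing, the $(k+1)$-st eigenvalue of the full matrix is at most the top eigenvalue of the reduced matrix. If the latter is below a fixed $L$, then by Schur complements the number of eigenvalues of the full matrix above $L$ equals the number of negative eigenvalues of $B^{-1}-Q_n(L)$. Here $B$ and $Q_n$ are formed from the $k$ deleted rows only. Since $B^{-1}\to-\infty$, this number is $k$ with probability tending to one as $n\to\infty$ and then $L\to\infty$. So exactly $k$ eigenvalues escape to $+\infty$. This proves the first assertion.

For the second, index the reduced model from $1$. Use primes for the model with $N$ more eigenvalues deleted, keeping the indices. Put $t=1-\theta/\theta'\in(0,1)$. Then
$$1/a_i'=1/a_i-t(1+1/a_i).$$
Since $b^*$ has finite type $N$, we have $a_N\asymp s$ and $s_0:=(n+\sum_{i>N}a_i^3)^{1/3}=o(s)$. For $i>N$ we have $a_i'-a_i=ta_i'(1+a_i)$. By Hölder's inequality,
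$$s^2\asymp\sum_{i\le N}a_i^2=\sum_{i>N}(a_i'^2-a_i^2)\le2t\Big(n+\sum_{i>N}a_i'^2a_i\Big)\le2ts'^2s_0 .$$
Hence $ts'^2/s\to\infty$.

If $ts$ were bounded along a subsequence, then $t(1+a_i)\le2ts_0\to0$ uniformly in $i>N$. This would give $s'\sim s_0$ and $ts'^2/s\to0$, a contradiction. So $ts\to\infty$, and therefore $(ts')^2=(ts)(ts'^2/s)\to\infty$. Finally,
$$s'\Big(1-\frac1{\theta'\ell_N}\Big)=-\frac{s'}{a_N'}\ge s'\Big(t-\frac1{a_N}\Big)=(1-o(1))\,ts'\to\infty .$$
This is the definition of a break. ∎

## 7. Proof of Corollary 4

It suffices to argue along subsequences satisfying (2).

**(i)** Sufficiency is Theorem 2(a). For necessity, suppose $b_1^*>0$. Since $\chi_1$ is nondegenerate, convergence of types shows that $(\chi_j)$ has the law of $(a\mathsf A_j+a')$ for some constants $a>0$ and $a'$. In particular,
$$\log\mathbb P(\chi_1>x)\sim-\tfrac23(x/a)^{3/2}.\tag{26}$$

Suppose first that $c_*=0$ and $\sum b_i^{*2}<\infty$. Then $b^*$ is a limit of finite types with bounded $\tau$. The top eigenvalue of $G$ is a $\sqrt{2\tau}$-Lipschitz function of standard Gaussian variables. By Gaussian concentration and Theorem 2(c), $\chi_1$ has a sub-Gaussian tail, contradicting (26).

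Otherwise, with $r=0$, we have $\psi(y)/y\to\infty$, so $y_*(x)=o(x)$. By Proposition 5, $m(x)=-y_*(x)+O_P(1)$ as $x\to\infty$, for $m\sim\Pi_0$. Hence $\beta=0$. The same reasoning for $b^*=0$ gives a function with the Airy$_1$ points, $\beta=0$, and asymptotics $-\sqrt x+O_P(1)$. Two elements of $\mathcal E$ with the same points and $\beta=0$ differ by a constant. So
$$m(x)=-a^{-3/2}\sqrt x+O_P(1).$$
By interlacing, the same holds under $\Pi_1$. Let $\chi_1'$ be the top point under $\Pi_1$. By (20),
$$Q(x)=\frac{g_1^2}{x-\chi_1'}-a^{-3/2}\sqrt x+O_P(1),$$
where $\chi_1'$ and the error term are independent of $g_1$. By (25), if $x>\chi_1'$ and $Q(x)>1/b_1^*$, then $\chi_1>x$. Therefore
$$\mathbb P(\chi_1>x)\ge\tfrac12\,\mathbb P\big(g_1^2>(x+C)(a^{-3/2}\sqrt x+C)\big)=\exp\big(-(\tfrac12+o(1))(x/a)^{3/2}\big).$$
This again contradicts (26).

**(ii)** Assume also that $\pi_1\to\pi^*$. Then $\langle\hat\xi_j,\xi_1\rangle^2\Rightarrow\pi^*\Omega_{1j}^2$ for $j\le N$.

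If $\pi^*=1$, then $\sum_{i\ge2}a_i^2\le(1-\pi_1)E=o(n)$. So $b_1^*=1$ and $\Omega_{11}^2=1$, which gives consistency.

Conversely, consistency forces $\pi^*>0$, and hence $b_1^*>0$ because $E\ge n$. By (25), $Q/(1-b_1^*Q)$ has a pole at every $\chi_j$, so all $\Omega_{1j}\neq0$. If $N\ge2$, this contradicts $\langle\hat\xi_2,\xi_1\rangle^2\to0$. So $N=1$, $\Omega_{11}^2=1$ and $\pi^*=1$.

**(iii)** By (22) and (24), the limit of $m_n^{(0)}$ is $-(x+1)+1/(x-\chi_1)$, with $\chi_1\sim N(-2,2+\gamma_1^*)$. Remove the top pole, and evaluate the remainder and its derivative at $\lambda_1$. Since $s/\sigma_1-s=1/b_1\to1$, we get
$$\frac s{n\theta}\Big(T_1-\frac n{\ell_1}\Big)=\sum_{j=2}^n\frac1{\lambda_1-\lambda_j}-\frac s{\sigma_1}\Rightarrow-(\chi_1+2),\qquad\Big(\frac s{n\theta}\Big)^2T_2\to1\ \text{ in probability}.$$
Also $(s/n\theta)^2(\kappa_1-3)n/\ell_1^2=\gamma_1/\sigma_1^2\to\gamma_1^*$. Finally, $2+\gamma_1^*>0$, because $\rho\le b_1^{-2}\to1$ and $\liminf\kappa_1>1$. Slutsky's theorem completes the proof. ∎

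## References

[An] T. W. Anderson, Asymptotic theory for principal component analysis, *Ann. Math. Statist.* 34 (1963).

[BBP] J. Baik, G. Ben Arous, S. Péché, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, *Ann. Probab.* 33 (2005).

[BP] A. Borodin, S. Péché, Airy kernel with two sets of parameters in directed percolation and random matrix theory, *J. Stat. Phys.* 132 (2008).

[BS] Z. Bai, J. Silverstein, *Spectral Analysis of Large Dimensional Random Matrices*, 2nd ed., Springer, 2010.

[BV] A. Bloemendal, B. Virág, Limits of spiked random matrices I, II, arXiv:1011.1877, arXiv:1109.3704.

[BW] Z. Bao, D. Wang, Eigenvector distribution in the critical regime of BBP transition, arXiv:2009.13143.

[BWZ] Z. Bao, D. Wang, Y. Zhu, Eigenvector distribution of random matrices under critical finite-rank deformations, arXiv:2605.30779.

[CHP] T. Cai, X. Han, G. Pan, Limiting laws for divergent spiked eigenvalues and largest nonspiked eigenvalue of sample covariance matrices, *Ann. Statist.* 48 (2020).

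[CL] G. Chen, X. Lyu, Tracy–Widom law for sample covariance matrices under quadratic form concentration, arXiv:2610.41416.

[CMS] G. Chapuy, M. Marcus, G. Schaeffer, A bijection for rooted maps on orientable surfaces, *SIAM J. Discrete Math.* 23 (2009).

[Di] E. Dimitrov, Airy wanderer line ensembles, preprint, 2024.

[DLH] T. H. Dinh, C. T. Le, M. T. Ho, Spectral reduction of sample covariance matrices and applications to principal component analysis, arXiv:2612.16989.

[DY] X. Ding, F. Yang, A necessary and sufficient condition for edge universality at the largest singular values of covariance matrices, arXiv:1607.06873.

[EK] N. El Karoui, Tracy–Widom limit for the largest eigenvalue of a large class of complex sample covariance matrices, *Ann. Probab.* 35 (2007).

[FS] O. Feldheim, S. Sodin, A universality result for the smallest eigenvalues of certain sample covariance matrices, *Geom. Funct. Anal.* 20 (2010).

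[FW] J. Fan, W. Wang, Asymptotics of empirical eigen-structure for ultra-high dimensional spiked covariance model, arXiv:1502.04733.

[Jo] I. Johnstone, On the distribution of the largest eigenvalue in principal components analysis, *Ann. Statist.* 29 (2001).

[KY] A. Knowles, J. Yin, Anisotropic local laws for random matrices, *Probab. Theory Related Fields* 169 (2017).

[LS] J. O. Lee, K. Schnelli, Tracy–Widom distribution for the largest eigenvalue of real sample covariance matrices with general population, arXiv:1409.4979.

[MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz, Noise stability of functions with low influences: invariance and optimality, *Ann. of Math.* 171 (2010).

[Ok] A. Okounkov, Random matrices and random permutations, *Int. Math. Res. Not.* (2000).

[Pa] D. Paul, Asymptotics of sample eigenstructure for a large dimensional spiked covariance model, *Statist. Sinica* 17 (2007).

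[PY] N. Pillai, J. Yin, Universality of covariance matrices, arXiv:1110.2501.

[RRV] J. Ramírez, B. Rider, B. Virág, Beta ensembles, stochastic Airy spectrum, and a diffusion, *J. Amer. Math. Soc.* 24 (2011).

[So] A. Soshnikov, A note on universality of the distribution of the largest eigenvalues in certain sample covariance matrices, *J. Stat. Phys.* 108 (2002).

[Sod] S. Sodin, Several applications of the moment method in random matrix theory, arXiv:1406.3410.

[TaV] T. Tao, V. Vu, Random covariance matrices: universality of local statistics of eigenvalues, *Ann. Probab.* 40 (2012).

[TV] P. Tran, V. Vu, Estimating eigenvectors and eigenspaces of covariance matrices: optimal bounds and conditions for consistency, arXiv:2607.23964.
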